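\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L_n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\q}{\mathfrak q}
\newcommand{\be}{\mathbf e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Weighted sums of eigenvalues]{Central limit theorem for arbitrary weighted sums of the eigenvalues of Wigner matrices}
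\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of a real or complex Wigner matrix. The entries may be discrete, and no moment matching is assumed. For arbitrary weights $a_l$ carried by the bulk indices, we show that the variance of $n\sum_l a_l\lambda_l$ is comparable to the square of a discrete $H^{-1/2}$ norm of the weights. The sum is asymptotically normal as soon as $\max_l|a_l|$ is negligible against its standard deviation. This covers partial sums over any set of bulk indices, as well as alternating sums. Without any smallness condition, its cumulants of order at least two agree asymptotically with those for the Gaussian ensembles, apart from an explicit term in the variance. We also prove universality and a central limit theorem for sums of smooth functions of consecutive gaps.
\end{abstract}
\maketitle

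\section{Introduction}

A Wigner matrix is a matrix $M_n=n^{-1/2}W_n$, where $W_n=(w_{jk})$ is an $n\times n$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix with independent centered entries on and above the diagonal. We work under the following assumption.

\smallskip
\noindent\emph{Condition $\mathbf C$. The $w_{jk}$, $j<k$, have a common law with $\E|w_{12}|^2=1$. If $\beta=2$, their real and imaginary parts are independent with variance $1/2$. The $w_{jj}$ have a common law with variance $\sigma^2>0$. Moreover $\Prob(|w_{jk}|\ge t)\le C e^{-t^{c}}$ for all $t>0$.}
\smallskip

Random sign matrices satisfy this condition. So do the Gaussian ensembles GOE and GUE, for which $\sigma^2=2/\beta$; a superscript $G$ will refer to them. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $M_n$, and let $\gamma_l$ be the $l/n$-quantile of the semicircle density $\rho_{sc}$. We fix $\delta\in(0,1/2)$ and put
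\[
x_l=n\lambda_l,\qquad g_l=x_{l+1}-x_l,\qquad I=[\delta n,(1-\delta)n]\cap\mathbb Z .
\]

Several functionals of the spectrum are known to have Gaussian fluctuations. For $\sum_lf(\lambda_l)$ with smooth $f$, see Lytova and Pastur \cite{LP}. For smooth entry densities and test functions supported in the bulk, Landon and Sosoe \cite{LS2} reached the regularity $H^{1/2+\varepsilon}$. Bao, Pan and Zhou \cite{BPZ} treated the partial sums $\sum_{l\le k}f(\lambda_l)$ when four moments match those of GUE. A single bulk eigenvalue was treated by Gustavsson \cite{Gu} and O'Rourke \cite{OR} in the Gaussian case. Moment matching was later removed, for one eigenvalue in \cite{BM,LS1} and for partial sums in \cite{LS1}. A single gap, on the other hand, has the non-Gaussian Gaudin--Mehta limit law \cite{EY}.

To leading order, all these statistics are linear combinations of the ordered eigenvalues. This leads to the question of which combinations
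\[
\cL[a]=\sum_{l\in I}a_lx_l
\]
are Gaussian, and which are universal. The central limit theorems above concern weights for which long wavelengths dominate. For oscillating weights such as $(-1)^l$, the fluctuation comes from order $n$ individual gaps, and convergence of local statistics does not determine it. Results of this second kind are known for special Gibbs measures: Soshnikov \cite{So} for spacings in the classical compact groups, Boursier \cite{Bo1,Bo2} for circular Riesz gases, and the estimates of Tao \cite{Ta} on gaps of GUE at fixed indices. We are not aware of a published one for general Wigner matrices.

Write $|a|$ and $|a|_\infty$ for the Euclidean and maximum norms, and define
\[
\|a\|^2=\int_{-\pi}^{\pi}\Big|\sum_la_le^{il\omega}\Big|^2\frac{d\omega}{|\omega|+1/n}.
\]
Note that $|a|\le\|a\|$. Our first result is as follows.

\begin{thm}\label{t1}
Assume Condition $\mathbf C$. Let $a=a^{(n)}\neq0$ be real weights supported in $I$.

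(i) There are $c,C>0$ and $n_0$, independent of $a$, such that for $n\ge n_0$
\[
c\|a\|^2\le\Var\cL[a]\le C\|a\|^2 .
\]

(ii) If $|a|_\infty/\|a\|\to0$, then
\[
\frac{\cL[a]-\E\cL[a]}{\sqrt{\Var\cL[a]}}\stackrel d\longrightarrow N(0,1),
\]
and all moments converge.
\end{thm}

By (i), the hypothesis of (ii) is the usual Lindeberg-type condition that each weight be negligible against the standard deviation. No rate is required. The example of a single gap shows that the condition cannot be dropped. It holds for $\lambda_k-\lambda_{k'}$ whenever $|k-k'|\to\infty$. It also holds for $\sum_{l\in J}\pm\lambda_l$, with any signs, whenever $J\subset I$ and $\#J\to\infty$. For instance, $\sum_{l\in I}(-1)^l\lambda_l$ has Gaussian fluctuations of exact order $n^{-1/2}$. For partial sums no condition remains.

\begin{cor}\label{c1}
Let $f\in C^2(\R)$ have bounded second derivative, with $f'>0$ on $(-2,2)$. For every sequence of nonempty sets $J_n\subset I$, the sum $\sum_{l\in J_n}f(\lambda_l)$, centered and divided by its standard deviation, converges in law to $N(0,1)$.
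\end{cor}

Theorem \ref{t1} will be deduced from a statement that also allows nonlinear functions of the gaps. Fix $r\ge0$ and consider
\begin{equation}\label{S}
\cS=\sum_{l\in I}a_lx_l+\sum_{l\in I}b_lf_l(g_l,\dots,g_{l+r}),\qquad \|a\|+|b|\le1 .
\end{equation}
Here $f_l\in C^\infty(\R^{r+1})$, $f_l(0)=0$, and the derivatives of each positive order are bounded uniformly in $l$ and $n$. Put $\alpha_1=\sum a_l$, $\alpha_2=\sum a_l\gamma_l$ and
\[
\Delta=\Big(\sigma^2-\frac2\beta\Big)\alpha_1^2+\frac12\Big(\E|w_{12}|^4-1-\frac2\beta\Big)\alpha_2^2 .
\]
We write $\kappa_p$ for the $p$-th cumulant.

\begin{thm}\label{t2}
Assume Condition $\mathbf C$.

(i) For each $p\ge2$ there is $c>0$ such that, uniformly over the statistics \eqref{S},
\[
\kappa_p(\cS)=\kappa_p^G(\cS)+\mathbf 1_{\{p=2\}}\Delta+O(n^{-c}),
\]
and these cumulants are bounded. If $a=0$, then also $\E\cS=\E^G\cS+O(n^{-c})$.

(ii) If $|a|_\infty+|b|_\infty\to0$, then $\kappa_p(\cS)\to0$ for all $p\ge3$. In particular $\cS$ is asymptotically normal whenever its variance stays away from zero.
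\end{thm}

\begin{rem}
Part (i) has no smallness assumption, so it applies to Gaussian and non-Gaussian directions alike. It says that the law of the entries affects the fluctuations of the bulk spectrum only through two modes. For example, $n^{-1/2}\sum_{l\in I}f(g_l)$ has asymptotically the same mean and the same Gaussian fluctuation for a sign matrix as for GOE.
\end{rem}

\begin{rem}
We do not treat weights at the spectral edges or discontinuous $f_l$. Nor do we prove that the condition in Theorem \ref{t1}(ii) is necessary for every sequence of weights.
\end{rem}

The proof has two parts. For the Gaussian ensembles we use the Helffer--Sj\"ostrand equation \cite{HS}, as was done for gradient fields in \cite{NS} and for particle gaps in \cite{EY,Bo1,Bo2}. The main step is to compare its random operator with the Hessian at the Hermite zeros, which gives a decay of correlations with constants independent of $n$. As with Bourgade's observable \cite{B}, the singularity at collisions is cancelled by testing against functions of the particle positions.

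For general entries we extrapolate to time zero from Gaussian divisible ensembles, where the homogenization theorem of \cite{B} applies. This is Richardson extrapolation. It takes the place of the reverse heat flow \cite{EPRSY}, which needs a smooth density. It is combined with a variant of the regularized eigenvalues of Landon, Lopatto and Marcinek \cite{LLM}.

The constants $c,C$ do not depend on $n$ or on the weights. We write $\xi^\circ=\xi-\E\xi$, and $\|\xi\|_p$ for the $L^p$ norm. The relation $\xi\prec t$ means that $\Prob(|\xi|>n^\varepsilon t)\le n^{-D}$ for all $\varepsilon,D>0$ and large $n$. The variables to which we apply it have polynomially bounded moments, so it passes to $L^p$ norms.

Section 2 collects tools for the Gaussian ensembles, and Section 3 proves the central limit theorem for them. Section 4 treats general Wigner matrices. The known results that we use are stated in the Appendix.

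\section{Preliminaries}

In this section and the next, $M_n$ is Gaussian. Let $I_k$ be the set $I$ with $\delta$ replaced by $2^{-k}\delta$, and let $\be_j$ be the standard basis of $\R^n$. The vector $x$ has the log-concave density proportional to
\[
\exp\Big(-\beta\Big[\frac{|x|^2}{4n}-\sum_{j<k}\log(x_k-x_j)\Big]\Big),\qquad x_1<\dots<x_n .
\]
With $x_{jk}=|x_j-x_k|$, the Hessian $\cH$ of the expression in square brackets is given by
\[
\ip v{\cH v}=\frac{|v|^2}{2n}+\sum_{j<k}\frac{(v_j-v_k)^2}{x_{jk}^2}.
\]
That expression is minimal at the vector $\zeta$ of rescaled Hermite zeros. Let $A$ be the value of $\cH$ at $\zeta$, and put $\zeta_{jk}=|\zeta_j-\zeta_k|$ and $s_j=(n/\min(j,n+1-j))^{1/3}$. By Lemma \ref{hermite}, for $d=|j-k|\ge1$,
\begin{equation}\label{zeta}
c\max\{d,(s_j+s_k)d^{2/3}\}\le\zeta_{jk}\le Cs_jd^{4/3},\qquad s_k\le Cs_jd^{1/3}.
\end{equation}
Also $\zeta_{jk}\asymp d$ for $j,k\in I_3$, and
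\begin{equation}\label{calogero}
\sum_{j<k}\frac{(v_j-v_k)^2}{\zeta_{jk}^4}\le|Av|^2,\qquad \frac{|v|}{2n}\le|Av| .
\end{equation}

On $\mathbb Z$, the form $n^{-1}|u|^2+\sum_{j<k}(u_j-u_k)^2/(j-k)^2$ is a Fourier multiplier comparable to $|\omega|+1/n$. It dominates $c\ip u{Au}$. Let $\mathcal D(u)$ be the same form with all indices restricted to $I_3$. Multiplying $u$ by a $C/n$-Lipschitz cutoff, we find for $a$ supported in $I_2$ that
\begin{equation}\label{dual}
|\ip au|\le C\|a\|\,\mathcal D(u)^{1/2},\qquad \ip a{A^{-1}a}\asymp\|a\|^2 .
\end{equation}
In particular $|\alpha_1|+|\alpha_2|\le C\|a\|$.

Put $\Gamma(h)=\ip h{\cH^{-1}h}$. The Brascamp--Lieb inequality \cite{BL} reads $\Var\Phi\le\beta^{-1}\E\Gamma(\nabla\Phi)$. Applied also to $|\Phi^\circ|^{p/2}$, it gives
\begin{equation}\label{BL}
\|\Phi^\circ\|_p\le C_p\|\Gamma(\nabla\Phi)^{1/2}\|_p,\qquad p\ge2 .
\end{equation}
By the Cauchy--Schwarz inequality,
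\begin{equation}\label{flow}
\Gamma\Big(w+\sum_{j<k}\theta_{jk}(\be_k-\be_j)\Big)\le 2n|w|^2+\sum_{j<k}\theta_{jk}^2x_{jk}^2 .
\end{equation}
We say that $\Phi$ is a \emph{gap function with envelope $\bar b$} if it is a Lipschitz function of the gaps with $|\partial\Phi/\partial g_l|\le\bar b_l$, where $\bar b$ is deterministic. We measure the regularity of the configuration around $x_j$ by
\[
Y_j=1+\max_{k\ne j}\frac{|x_{jk}-\zeta_{jk}|}{(s_j+s_k)|j-k|^{1/20}} .
\]

\begin{lem}\label{moments}
Let $p\ge2$ be fixed.

(i) If $a$ is supported in $I_2$, then $\|\Gamma(a)^{1/2}\|_p\le C\|a\|$. If $\Phi$ is a gap function with envelope $\bar b$ supported in $I_2$, then $\|\Gamma(\nabla\Phi)^{1/2}\|_p\le C|\bar b|$.

(ii) We have $\|Y_j\|_p\le C$ for $j\in I_2$, and $Y_j\prec1$ for all $j$.
\end{lem}

\begin{proof}
Lemma \ref{gauss}(i) gives $\E g_l\le C$ in the bulk. The law of $g_l$ is log-concave, so $\|g_l\|_p\le C$, and hence $\|x_{jk}\|_p\le C|j-k|$ on $I_3$. By \eqref{dual} and duality,
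\[
a=w+\sum_{j<k\text{ in }I_3}\theta_{jk}(\be_k-\be_j)\quad\text{with}\quad n|w|^2+\sum\theta_{jk}^2(k-j)^2\le C\|a\|^2 .
\]
Both claims in (i) now follow from \eqref{flow}.

We have $\|\be_k-\be_j\|^2\le C\log(2+|j-k|)$. Thus (i) with a smaller $\delta$, \eqref{BL} and Lemma \ref{gauss}(i) yield $\|x_{jk}-\zeta_{jk}\|_p\le C\log(2+|j-k|)$ for $j,k\in I_3$. For large $p$ we may sum the $p$-th powers over $k$. If $j\in I_2$ and $k\notin I_3$, then $|j-k|\ge cn$ and rigidity (Lemma \ref{rigid}) suffices. Rigidity also gives $Y_j\prec1$.
\end{proof}

Put $N_j=CY_j^2$ with $C$ large. By \eqref{zeta},
\begin{equation}\label{far}
|k-j|\ge N_j\quad\Longrightarrow\quad x_{jk}\ge\tfrac12\zeta_{jk}>3(s_j+s_k).
\end{equation}

We next set up the Helffer--Sj\"ostrand equation. We do it on the space of matrices, which avoids boundary conditions at collisions. A \emph{field} is a map $\psi:x\mapsto\R^n$. It defines a matrix-valued function $\sum_j\psi_j(x)P_j$ of $X=nM_n$, where the $P_j$ are the spectral projections. We call $\psi$ \emph{admissible} if this function is bounded and Lipschitz. For $m\ge1/(2n)$ let $\cH_m=\cH+m-1/(2n)$ and $A_m=A+m-1/(2n)$. Define
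\begin{align*}
\q(\psi,\chi)&=\beta^{-1}\sum_j\ip{\nabla\psi_j}{\nabla\chi_j}+\ip\psi{\cH_m\chi},\\
\cE_j(\psi)&=|\nabla\psi_j|^2+m\psi_j^2+\sum_{k\ne j}\frac{(\psi_j-\psi_k)^2}{x_{jk}^2}.
\end{align*}
Then $\sum_j\cE_j(\psi)\asymp\q(\psi,\psi)$. Let $\q^0$ be the form $\q$ with $A_m$ in place of $\cH_m$.

\begin{lem}\label{HS}
For every bounded field $h$ there is an admissible field $\psi=\cG_mh$ such that $\E\q(\psi,\chi)=\E\ip h\chi$ for all admissible $\chi$. It satisfies
\begin{equation}\label{apriori}
m^2|\psi|^2+m\sum_j\cE_j(\psi)\le C\sup|h|^2,\qquad \E\q(\psi,\psi)\le\E\Gamma(h).
\end{equation}
The $\cG_m$ are the resolvents of a self-adjoint operator on square integrable fields. With $\cG=\cG_{1/(2n)}$, Lipschitz functions $\Phi,\Psi$ of $x$ satisfy
\begin{equation}\label{cov}
\Cov(\Phi,\Psi)=\beta^{-1}\E\ip{\nabla\Psi}{\cG\nabla\Phi}.
\end{equation}
\end{lem}

\begin{proof}
The matrix $X$ is a standard Gaussian vector scaled by $\sqrt{2n/\beta}$. Let $T_t$ be the Ornstein--Uhlenbeck semigroup with Dirichlet form $\beta^{-1}\E|\nabla\cdot|^2$. Apply $\int_0^\infty e^{-mt}T_t\,dt$ entrywise to $\sum h_jP_j$. The result commutes with conjugation, so it has the form $\Xi=\sum\psi_jP_j$. First order perturbation theory gives
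\[
|\nabla\Xi|^2=\sum_j|\nabla\psi_j|^2+\beta\sum_{j<k}\frac{(\psi_j-\psi_k)^2}{x_{jk}^2}.
\]
Thus $\q(\psi,\psi)=\beta^{-1}|\nabla\Xi|^2+m|\Xi|^2$, and the resolvent equation is the stated identity.

Mehler's formula and Bessel's inequality give $|\nabla T_tF|\le Ct^{-1/2}\sup|F|$ in Hilbert--Schmidt norm. This proves the first bound in \eqref{apriori}. The second follows by taking $\chi=\psi$. Finally, \eqref{cov} is the Gaussian covariance identity, which comes from $\nabla T_t=e^{-t/(2n)}T_t\nabla$.
\end{proof}

\section{CLTs for the Gaussian case}

We shall show that slowly varying weights are Gaussian and independent of the rest, and that distant groups of gaps are almost independent. Both facts rest on a comparison of $\q$ with $\q^0$.

A bounded Lipschitz field $v$ need not be admissible, since $v_j$ and $v_{j+1}$ may differ at a collision. We therefore average it. Let $K(u)=\min\{1,(2-|u|)_+\}$ and
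\[
V(y)=\frac{\sum_kv_kK((y-x_k)/s_k)}{\max\{1,\sum_kK((y-x_k)/s_k)\}},\qquad \hat v_j=V(x_j).
\]
The function $V$ is bounded and Lipschitz in $(y,x)$. Lipschitz functions of Hermitian matrices are Lipschitz in Hilbert--Schmidt norm, so $\hat v$ is admissible. Define
\begin{align*}
\Lambda_j^2&=\sum_{k\ne j}\Big[|j-k|^{1/10}\frac{(v_k-v_j)^2}{\zeta_{jk}^4}+\frac{m(v_k-v_j)^2+|\nabla(v_k-v_j)|^2}{\zeta_{jk}^2}\Big],\\
\cN(v)&=|A_mv|^2+\sum_i\ip{\partial_iv}{A_m\partial_iv}.
\end{align*}

\begin{lem}\label{compare}
Let $\psi$ be admissible. Almost everywhere, $|\hat v_j-v_j|\le CY_j^Cs_j^2\Lambda_j$ and
\begin{equation}\label{cmp}
|\q(\psi,\hat v)-\q^0(\psi,v)|\le C\sum_jY_j^Cs_j\,\cE_j(\psi)^{1/2}\Lambda_j .
\end{equation}
Moreover,
\begin{equation}\label{Lam}
\sum_{j\in I_2}\Lambda_j^2\le C\cN(v),\qquad\sum_{j=1}^n\Lambda_j^2\le Cn^{1/10}\cN(v).
\end{equation}
\end{lem}

\begin{proof}
Put $w=\hat v-v$. In this proof, $\lesssim$ allows a factor $CY_j^C$. If $|y-x_j|\le s_j$, then by \eqref{far}, $V(y)$ is a convex combination of the $v_k$ with $|k-j|<N_j$. The derivatives of the coefficients in $y$ and $x$ are $\lesssim s_j^{-1}$, and for these $k$ we have $\zeta_{jk}\lesssim s_j$. Hence
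\[
|w_j|\lesssim s_j^2\Lambda_j,\qquad \sqrt m\,|w_j|+|\nabla w_j|+|V'(y)|\lesssim s_j\Lambda_j .
\]
This bounds the gradient terms and the terms containing $m$ in \eqref{cmp}. What remains is
\[
\sum_{j<k}\frac{\psi_k-\psi_j}{x_{jk}}\,r_{jk},\qquad r_{jk}=\frac{\hat v_k-\hat v_j}{x_{jk}}-\frac{x_{jk}(v_k-v_j)}{\zeta_{jk}^2}.
\]
Label each pair so that $s_j\ge s_k$. If $x_{jk}\le s_j$, the bound on $V'$ gives $|r_{jk}|\lesssim s_j\Lambda_j$, and there are at most $2N_j$ such $k$. If $x_{jk}>s_j$, then \eqref{zeta} and \eqref{far} give $\zeta_{jk}\le C\min(Y_j,Y_k)^Cx_{jk}$. In this case
\[
r_{jk}=\frac{w_k-w_j}{x_{jk}}+(v_k-v_j)\frac{\zeta_{jk}^2-x_{jk}^2}{x_{jk}\zeta_{jk}^2},
\]
and the last term is $\lesssim s_j|j-k|^{1/20}|v_k-v_j|/\zeta_{jk}^2$. Assign the term containing $w_k$ to the index $k$, and the other terms to $j$. Then \eqref{cmp} follows from the Cauchy--Schwarz inequality and $\sum_k\zeta_{jk}^{-2}\le Cs_j^{-2}$.

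The second bound in \eqref{Lam} follows from \eqref{calogero} and $m\ip v{A_mv}\le|A_mv|^2$. For the first, only the factor $|j-k|^{1/10}$ needs attention. If $k\in I_3$, use
\[
(v_k-v_j)^2\le|k-j|\sum_{l\text{ between }j,k}(v_{l+1}-v_l)^2
\]
and $\sum_dd^{1/10-2}<\infty$. The indices $k\notin I_3$ contribute at most $Cn^{1/10-3}|v|^2$. Both parts are bounded by $C|Av|^2$, by \eqref{calogero}.
\end{proof}

\begin{prop}\label{slow}
Let $a$ be supported in $I_1$. Suppose that $\E\Gamma(\nabla\Phi)\le1$ and $|\partial_j\Phi|\le\bar h_j$, where $\bar h$ is deterministic, supported in $I_1$, and $|\bar h|\le1$. Then
\[
\big|\Cov(\cL[a],\Phi)-\beta^{-1}\E\ip{A^{-1}a}{\nabla\Phi}\big|\le C\big(|a|+n^{-1/10}\|a\|\big).
\]
\end{prop}

\begin{proof}
Take $m=1/(2n)$, $\psi=\cG\nabla\Phi$ and the constant field $v=A^{-1}a$. Then $\cN(v)=|a|^2$, and by Lemma \ref{HS}
\[
\beta\Cov(\cL[a],\Phi)=\E\q^0(\psi,v),\qquad \E\q(\psi,\hat v)=\E\ip{\nabla\Phi}{\hat v}.
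\]
The $\Lambda_j$ are deterministic and $\E\sum\cE_j\le C$. By Lemmas \ref{moments} and \ref{compare}, both $\E|\ip{\nabla\Phi}{\hat v-v}|$ and the expectation of the part $j\in I_2$ of \eqref{cmp} are at most $C|a|$.

For the other indices, choose a $C/n$-Lipschitz cutoff $\eta$ that vanishes on $I_1$ and equals $1$ within distance $\delta n/8$ of the complement of $I_2$. Then $A(\eta v)=[A,\eta]v$, and the entries of the commutator are $O(1/(n|j-k|))$. Since $|v|^2\le Cn\|a\|^2$, we get $|A(\eta v)|^2\le Cn^{-1}\log^2n\,\|a\|^2$.

Apply \eqref{calogero} to $\eta v$. The pairs with $j\notin I_2$ and $\eta_k\neq1$ have $|j-k|\ge cn$, and $m\ip v{Av}\le C\|a\|^2/n$. Thus
\[
\sum_{j\notin I_2}\Lambda_j^2\le Cn^{-9/10}\log^2n\,\|a\|^2 .
\]
As $s_j\le n^{1/3}$ and $Y_j\prec1$, these indices contribute $O(n^{-1/10}\|a\|)$.
\end{proof}

In the next two lemmas, $J=[l_0,l_1]\subset I_1$ and $l_1-l_0\le L$ with $L\ge1$. The source is
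\begin{equation}\label{source}
h=\sum_{l_0\le l<l_1}b_l(x)(\be_{l+1}-\be_l),\qquad |b_l(x)|\le\bar b_l,\quad|\bar b|\le1,
\end{equation}
and $\psi=\cG_mh$ with $1/(2n)\le m\le1$. The first lemma is a localization estimate of Agmon type.

\begin{lem}\label{agmon}
For $d\ge1$ and any $D>0$,
\[
\E\sum_{\dist(j,J)\ge d}\cE_j(\psi)\le Cd^{-1}\E|\psi|^2+C_Dd^{-D}m^{-2}.
\]
\end{lem}

\begin{proof}
Let $\eta_j=\min\{1,\dist(x_j,[x_{l_0},x_{l_1}])/(cd)\}$ with $c$ small. The fields $\eta\psi$ and $\eta^2\psi$ are admissible and $\eta h=0$. So $\E\q(\psi,\eta^2\psi)=0$, which gives
\[
\E\q(\eta\psi,\eta\psi)=\E\Big[\beta^{-1}\sum_j|\nabla\eta_j|^2\psi_j^2+\sum_{j<k}\frac{(\eta_j-\eta_k)^2}{x_{jk}^2}\psi_j\psi_k\Big].
\]
We have $|\nabla\eta_j|\le C/d$ and
\[
\frac{|\eta_j-\eta_k|}{x_{jk}}\le\frac C{d+\min(x_{kl_0},x_{kl_1})}.
\]
By \eqref{far}, it follows that $\sum_k(\eta_j-\eta_k)^2x_{jk}^{-2}\le C/d+C(N_{l_0}+N_{l_1})/d^2$ for every $j$.

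Consider the event $N_{l_0}+N_{l_1}\le d$. On it, these row sums are $O(1/d)$, and $\eta_j$ is locally equal to $1$ when $\dist(j,J)\ge d$. For such $j$,
\[
\cE_j(\psi)\le2\cE_j(\eta\psi)+2\sum_k\frac{(\eta_j-\eta_k)^2}{x_{jk}^2}\psi_k^2 .
\]
This yields the first term of the claim. The complementary event has probability $O(d^{-D})$ for every $D$. On it we use the pointwise bounds \eqref{apriori} and the moments of $N_{l_0},N_{l_1}$.
\end{proof}

The trivial bound on $\E|\psi|^2$ is $C/m$. The following improvement is the main estimate of this section.

\begin{lem}\label{L2}
For every $\varepsilon>0$ we have $\E|\psi|^2\le C_\varepsilon(L/m)^\varepsilon$.
\end{lem}

\begin{proof}
Take $v=A_m^{-1}\psi$ and put $Z^2=\E\cN(v)$. Then
\[
\q^0(\psi,v)=|\psi|^2+\beta^{-1}\sum_i\ip{\partial_i\psi}{A_m^{-1}\partial_i\psi}\ge\tfrac12\cN(v),\qquad \E|\psi|^2\le Z^2 .
\]
Also $\cN(v)\le Cm^{-2}$ pointwise, by \eqref{apriori}. Testing the equation for $\psi$ against $\hat v$ gives
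\[
\tfrac12Z^2\le|\E\ip h{\hat v}|+C\,\E\sum_jY_j^Cs_j\cE_j^{1/2}\Lambda_j .
\]
The first term is at most $C\E\sum_l\bar b_l(Y_l^C\Lambda_l+Y_{l+1}^C\Lambda_{l+1})\le CZ$.

Let $M=M_0L/m$, where $M_0$ is a large constant. Divide $I_2$ into the core $\dist(j,J)<M$ and the shells $d\le\dist(j,J)<2d$, for $d=M,2M,4M,\dots$. For the core put $d=M$. Each of these sets has $O(d)$ elements. So $\max Y_j^C\le d^\varepsilon$ on it, except on an event of probability $O(d^{-D})$. Since $1/m\le d$, the pointwise bounds show that this event contributes $O(1/d)$.

Outside that event we use \eqref{Lam} and the Cauchy--Schwarz inequality. The core contributes at most $CM^\varepsilon Z$, because $\E\q(\psi,\psi)\le\E\Gamma(h)\le C$. By Lemma \ref{agmon}, a shell contributes at most $Cd^\varepsilon(d^{-1/2}Z+d^{-2})Z$.

The indices outside $I_2$ are at distance at least $cn$ from $J$, and $1/m\le2n$. In the same way they contribute at most
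\[
Cn^{\varepsilon+1/3+1/20}(n^{-1/2}Z+n^{-2})Z+C/n .
\]
For small $\varepsilon$ we obtain
\[
Z^2\le C(M^{\varepsilon-1/2}+n^{-1/10})Z^2+CM^\varepsilon Z+C .
\]
For large $M_0$ and $n$ the first term can be absorbed, and $Z\le CM^\varepsilon$.
\end{proof}

\begin{prop}\label{decay}
Let $k$ and $\ell\ge1$ be integers. Let $\Phi$ and $\Phi'$ be gap functions of the particles in $I_1$, with envelopes $\bar b$ and $\bar b'$ supported in $\{l\le k-\ell\}$ and $\{l\ge k+\ell\}$ respectively. Then
\[
|\Cov(\Phi,\Phi')|\le C\ell^{-1/3}|\bar b|\,|\bar b'| .
\]
\end{prop}

\begin{proof}
First let $h,h'$ be of the form \eqref{source}, on intervals $J,J'$ of length at most $L$ and at distance at least $L$. The resolvent identity gives
\[
\E\ip{h'}{\cG h}=\E\ip{h'}{\cG_{1/L}h}+\int_{1/(2n)}^{1/L}\E\ip{\cG_mh'}{\cG_mh}\,dm .
\]
By Lemma \ref{L2}, the integral is $O(L^{2\varepsilon-1})$. The first term is bounded by $\E\sum_l\bar b'_lg_l\,\cE_l(\cG_{1/L}h)^{1/2}$. This is $O(L^{\varepsilon-1/2})$ by Lemmas \ref{agmon} and \ref{L2}. Hence $|\E\ip{h'}{\cG h}|\le CL^{-1/3}$.

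Now cut $\nabla\Phi$ and $\nabla\Phi'$ into pieces according to $2^i\ell\le|l-k|<2^{i+1}\ell$. The bound just proved applies to the pieces $i$ and $i'$ with $L=2^{\max(i,i')}\ell$. Sum over $i,i'$ and use \eqref{cov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(ii) for the Gaussian ensembles]
All moments of $\cS^\circ$ are bounded, by \eqref{BL} and Lemma \ref{moments}. It therefore suffices to show that every subsequential limit law of $\cS^\circ$ is Gaussian, possibly degenerate.

Fix an integer $R$ and let $\bar a_l=R^{-1}\sum_{0\le i<R}a_{l-i}$. On the Fourier side we see that $\|\bar a\|\le1$ and $|\bar a|\le CR^{-1/2}$. Write $\cS=\cL[\bar a]+F$ and
\[
\varphi(\xi,\xi')=\E\exp\big(i\xi\cL[\bar a]^\circ+i\xi'F^\circ\big),
\]
with $\xi,\xi'$ in a fixed bounded set. Apply Proposition \ref{slow} to $\bar a$ and to this exponential. Its hypotheses hold up to constants independent of $R$. If $F_0$ is the nonlinear part of $\cS$, then $|\ip{A^{-1}\bar a}{\nabla F_0}|\le C|\bar a|$ by \eqref{calogero}. Thus
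\[
\partial_\xi\varphi=-(u\xi+u'\xi')\varphi+O(R^{-1/2}+n^{-1/10}).
\]
Here $u=\beta^{-1}\ip{\bar a}{A^{-1}\bar a}$ and $u'=\beta^{-1}\ip{a-\bar a}{A^{-1}\bar a}$ are bounded uniformly in $R$. Integrating,
\begin{equation}\label{phi}
\varphi(\xi,\xi)=e^{-(u/2+u')\xi^2}\varphi(0,\xi)+O(R^{-1/2}+n^{-1/10}).
\end{equation}

The remainder is $F=\sum_{l\in I}F_l$, where
\[
F_l=a_l\Big(x_l-R^{-1}\sum_{0\le i<R}x_{l+i}\Big)+b_lf_l(g_l,\dots,g_{l+r}).
\]
Each $F_l$ is a function of at most $R+r$ consecutive gaps, with envelope $O(c_l)$, where $c_l=|a_l|+|b_l|$.

We use the block argument of Newman \cite{Ne}. Since $\max c_l\to0$, we can divide $I$ into $K$ intervals, each with $\sum c_l^2\le C/K$. Fix $\ell>R+r$ and delete the last $3\ell$ terms of each interval. This changes $F^\circ$ by $o(1)$ in $L^2$. Let $B_1,\dots,B_K$ be the remaining centered block sums. Proposition \ref{decay}, applied $K-1$ times, gives
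\[
\Big|\E e^{i\xi\sum_kB_k}-\prod_k\E e^{i\xi B_k}\Big|\le C_RK\ell^{-1/3}.
\]
Also $\|B_k\|_3\le C_RK^{-1/2}$, so the product is $\exp(-\xi^2\sum_k\Var B_k/2)+O_R(K^{-1/2})$.

Insert this in \eqref{phi}, and let $n$, $\ell$, $K$ and $R$ tend to infinity in this order. Every limit of the characteristic functions of $\cS^\circ$ is then a pointwise limit of functions $e^{-v\xi^2/2}$, so it is Gaussian.
\end{proof}

\section{CLTs for Wigner matrices}

We now prove Theorem \ref{t2}(i). The statistic $\cS$ is not smooth in the matrix entries near small gaps, so we first regularize it.

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta(u)+\vartheta(1-u)=1$. For a scale $n^{-1/4}\le\eta\le1$ put
\[
N_\eta(E)=\sum_j\vartheta\Big(\frac12+\frac{E-x_j}{2\eta}\Big),\qquad
x_l^\eta=\int_\R\big[\mathbf 1_{\{E>0\}}-\vartheta(N_\eta(E)-l+1)\big]\,dE .
\]
The function $\vartheta(N_\eta(E)-l+1)$ is $0$ for $E\le x_l-\eta$ and $1$ for $E\ge x_l+\eta$. Hence $|x_l^\eta-x_l|\le\eta$. By the symmetry of $\vartheta$, we have $x_l^\eta=x_l$ if $g_{l-1},g_l\ge2\eta$. Further, $x_l^\eta$ is nondecreasing in each $x_j$ and commutes with translations of $x$. Therefore
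\begin{equation}\label{grad}
\nabla(x_l^\eta-x_l)=\sum_{j:\,x_{jl}\le2\eta}\pi_{lj}(\be_j-\be_l),\qquad \pi_{lj}\ge0,\quad\sum_j\pi_{lj}=1 .
\end{equation}
By a \emph{coordinate} of $W_n$ we mean a diagonal entry, or the real or imaginary part of an entry above the diagonal.

\begin{lem}\label{deriv}
Every partial derivative of $x_l^\eta$ of order $k\ge1$ in the coordinates of $W_n$ is $O_\prec(\eta(\sqrt n\eta)^{-k})$. The bound remains true, uniformly, if boundedly many coordinates are replaced by arbitrary values of size at most $n^{1/10}$. It is always at most $n^{C_k}$.
\end{lem}

\begin{proof}
By Lemma \ref{rigid}, the entries of $(M_n-E-in^{\varepsilon-1})^{-1}$ are bounded. The resolvent identity shows that this survives the replacement. By the monotonicity in the same lemma, the entries of $(X-z)^{-1}$, where $X=\sqrt nW_n$, are $O_\prec(1/(n|\im z|))$ for $0<|\im z|\le1$.

A first derivative of $N_\eta(E)$ is $\sqrt n$ times a bounded combination of at most two entries of $f(X)$, where $f$ is a bump of width $2\eta$ and height $O(1/\eta)$. Represent $f(X)$ by the Helffer--Sj\"ostrand formula. We use an extension $\tilde f$ supported in a square of side $2\eta$, with $|\bar\partial\tilde f|\le C\eta^{-2}(|\im z|/\eta)^k$. Then $k-1$ more derivatives produce a factor $n^{(k-1)/2}$ and products of $k$ resolvent entries. Hence the derivatives of $N_\eta(E)$ of order $k$ are $O_\prec((\sqrt n\eta)^{-k})$, uniformly in $E$.

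Only $|E-x_l|\le\eta$ contributes to the derivatives of $x_l^\eta$, so the chain rule gives the claim. The last assertion follows from $\|(X-z)^{-1}\|\le1/|\im z|$.
\end{proof}

Next we construct a path of Gaussian divisible ensembles. Let $\nu$ be the law of an off-diagonal coordinate. Let $\nu^*$ be a two-point law with the same mean and variance and twice the third moment. For $0\le t\le1/3$ put $\theta(t)=e^{3t/2}-1$.

Let $M'(t)$ be the Wigner matrix obtained from $M_n$ by replacing each such $\nu$ with $(1-\theta(t))\nu+\theta(t)\nu^*$. With an independent Gaussian matrix $G$, set
\[
M(t)=e^{-t/2}M'(t)+\sqrt{1-e^{-t}}\,G .
\]
Then $M(0)$ has the law of $M_n$. The first three moments of the off-diagonal coordinates of $M(t)$ do not depend on $t$. We write $\E_t$ for expectation with respect to $M(t)$.

\begin{lem}\label{extra}
Let $\eta\le\eta'$, and let $F$ be a smooth function of $(x^\eta,x^{\eta'})$. Suppose that for each $k\ge0$ the absolute values of its partial derivatives of order $k$ sum to at most
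\[
C_k\eta^{-k}(n+|x^\eta|+|x^{\eta'}|)^{C_0}.
\]
Let $\phi(t)$ be a fixed polynomial in finitely many expectations $\E_tF$ of this kind. If $t\le n^{-c}\eta^4$, then for every $D$ there is a fixed $J$ such that
\[
\phi(0)=\sum_{i=1}^J(-1)^{i-1}\binom Ji\phi(it)+O(n^{-D}).
\]
The coefficients in this sum add up to $1$.
\end{lem}

\begin{proof}
We claim that $|\phi^{(J)}|\le C_Jn^{C_1}\eta^{-4J}$ on $[0,1/3]$, with $C_1$ independent of $J$. The $J$-th difference of $\phi$ with step $t$ is then $O(n^{C_1-cJ})$, which proves the lemma. By the Leibniz rule it is enough to treat $\phi(t)=\E_tF$.

Consider one off-diagonal coordinate $w$, and let $P_t=e^{t\mathsf L}$ be its Ornstein--Uhlenbeck semigroup. Then
\[
\E_tf(w)=(1-\theta(t))\nu(P_tf)+\theta(t)\nu^*(P_tf).
\]
For $j\ge1$, the $j$-th derivative in $t$ is a bounded combination of $\nu(P_t\mathsf L^if)$ and $\nu^*(P_t\mathsf L^if)$ with $i\le j$. It vanishes when $f$ is a cubic polynomial. Subtract from $f$ its cubic Taylor polynomial at $0$ and use the integral form of the remainder. We get
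\[
\frac{d^j}{dt^j}\E_tf(w)=\sum_{k=4}^{2j+4}\int f^{(k)}\,d\nu_{k,j,t},
\]
where the signed measures $\nu_{k,j,t}$ have uniformly bounded mass and stretched exponential tails. For a diagonal coordinate the same holds with the sum starting at $k=2$.

The coordinates are independent, so $\phi^{(J)}$ is a sum over sets of at most $J$ coordinates. In each term, $F$ is differentiated at least four times in each chosen off-diagonal coordinate, and at least twice in each chosen diagonal one. By Lemma \ref{deriv} and the chain rule, a derivative of total order $k$ is $O_\prec(n^{C}(\sqrt n\eta)^{-k})$, with $C$ independent of $k$. The exceptional event and coordinate values above $n^{1/10}$ contribute negligibly.

Summing over an off-diagonal coordinate therefore costs $n^2(\sqrt n\eta)^{-4}=\eta^{-4}$. Summing over a diagonal one costs $n(\sqrt n\eta)^{-2}\le\eta^{-4}$. This proves the claim.
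\end{proof}

Let $\cS_\eta=\cS(x^\eta)$ and $\cR_\eta=\cS_\eta-\cS$. We show that this error is negligible, although it is a sum of order $n$ terms.

\begin{lem}\label{remove}
Let $\eta_0=n^{-\tau}$ with $0<\tau\le1/10$ fixed. For every $p$ there is $c>0$ such that, under Condition $\mathbf C$,
\[
\|\cR_{\eta_0}-\E^G\cR_{\eta_0}\|_p=O(n^{-c}).
\]
\end{lem}

\begin{proof}
We may take $p$ even. Put
\[
c_k=\sum_{|l-k|\le r+1}(|a_l|+|b_l|),\qquad U_u=\sum_kc_k\mathbf 1_{\{g_k\le u\}} .
\]
Then $|c|\le C$ and $\sum c_k\le C\sqrt n$. The $l$-th term of $\cR_\eta$ vanishes unless $g_k\le2\eta$ for some $|k-l|\le r+1$. So $|\cR_\eta|\le C\eta U_{2\eta}$.

We first record two bounds for the Gaussian ensembles, valid for $n^{-1}\le u\le1$:
\begin{equation}\label{RG}
\|\cR_\eta^\circ\|_p\le C\eta,\qquad \|U_u\|_p\prec1+\sqrt n\,u^2 .
\end{equation}
The gradient of $\cR_\eta$ is a combination of the vectors \eqref{grad}, with coefficients $O(c_l)$, and of the vectors $\be_{l+1}-\be_l$, with coefficients $O(\eta c_l)$. So the first bound follows from \eqref{BL} and \eqref{flow}. For the second, dominate $U_u$ by $\sum c_k\chi(g_k/u)$ with a smooth compactly supported $\chi$. By \eqref{flow}, this sum has $\Gamma\le C$. Its mean is $O_\prec(\sqrt nu^2)$ by Lemma \ref{gauss}(ii).

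Now couple the rescaled spectrum $x$ of $M(t)$ with a Gaussian spectrum $y$ as in Lemma \ref{homog}. Their bulk gaps differ by $O_\prec(1/(nt))$. Along the segment from $x$ to $y$, rigidity restricts the sum in \eqref{grad} to $|j-l|\prec1$. Hence
\begin{equation}\label{Rc}
|\cR_\eta(x)-\cR_\eta(y)|\prec\frac{\sqrt n}{nt}.
\end{equation}
If $\eta'\ge\eta$ and $1/(nt)\le n^{-c}\eta'$, only the terms near a small gap of $y$ contribute. Then \eqref{Rc} holds with $U_{3\eta'}(y)$ in place of $\sqrt n$.

We pass through the scales $\eta_1=n^{-0.12}$ and $\eta_2=n^{-0.18}$.

\emph{From $\eta_0$ to $\eta_1$.} Let $Q=\cS_{\eta_1}-\cS_{\eta_0}=\cR_{\eta_1}-\cR_{\eta_0}$ and $t=n^{-0.49}$. The right side of \eqref{Rc} is $n^{-0.01}$. Together with \eqref{RG}, this gives $\E_{it}(Q-\E^GQ)^p=O(n^{-cp})$ for each fixed $i\ge1$. Since $t=n^{-0.01}\eta_1^4$, Lemma \ref{extra} gives the same bound at time $0$.

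\emph{From $\eta_1$ to $\eta_2$.} Let $Q=\cS_{\eta_2}-\cS_{\eta_1}$ and $t=n^{-0.73}=n^{-0.01}\eta_2^4$. Now $1/(nt)=n^{-0.27}$, while $\|U_{3\eta_1}(y)\|_p\prec n^{0.26}$. The refined form of \eqref{Rc} gives an error $O_\prec(n^{-0.01})$ in $L^p$. We conclude as before.

\emph{Below $\eta_2$.} Take a smooth $\chi$ with $\mathbf 1_{[-4,4]}\le\chi\le\mathbf 1_{[-5,5]}$, and put
\[
\tilde U=\sum_kc_k\chi\big((x^{\eta_2}_{k+1}-x^{\eta_2}_k)/\eta_2\big).
\]
Then $U_{2\eta_2}\le\tilde U\le U_{7\eta_2}$. At the times $it$, with $t=n^{-0.73}$, the coupling gives $\tilde U(x)\le U_{8\eta_2}(y)$ outside an event of probability $O(n^{-D})$. So $\|\tilde U\|_p\prec n^{0.14}$ at these times. By Lemma \ref{extra} the same is true at time $0$. Consequently $\|\cR_{\eta_2}\|_p\prec n^{-0.04}$, both for $M_n$ and for the Gaussian ensemble.

Adding the three estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
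Fix an even $p$; we treat all orders $2\le k\le p$ together. Let $t_0=n^{-1/(10p)}$ and $\eta=t_0^{1/5}$. Let $t$ be a fixed positive integer multiple of $t_0$. Apply Lemma \ref{homog} with $M'=M'(t)$.

Choose $\phi\in C^2_c((-3,3))$ with $\phi'=\sum_la_lp_l$ on $[-5/2,5/2]$, where $p_l$ is defined in that lemma. Since $\im z_l\asymp t$, \eqref{dual} allows us to take $\|\phi\|_{C^2}\le Ct^{-3}$. Rigidity gives $\sum_j(\lambda_j-\gamma_j)^2\prec1/n$. By Taylor's formula and $\sum|a_l|\le\sqrt n$,
\[
\ip a{x-y}=\Tr\phi(M')-\Tr\phi(G')+O_\prec(n^{-1/2}t^{-1}).
\]
The nonlinear part of $\cS$ and the term $\cR_\eta$ are controlled by the coupling of the gaps, as in \eqref{Rc}. Therefore
\[
\cS_\eta(x)=\big[\cS_\eta(y)-\Tr\phi(G')\big]+\Tr\phi(M')+O_\prec(n^{-1/2}t^{-1}).
\]
The bracket is independent of $M'$, and its law does not depend on the law of $M'$. After centering, both main terms are $O(t^{-3})$ in $L^p$, by Lemma \ref{moments}, \eqref{RG} and Lemma \ref{CES}.

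Cumulants of independent variables add. Subtracting the corresponding identity for Gaussian $M'$, we find that the $k$-th cumulant of $\cS_\eta$ under $M(t)$ equals
\[
\kappa_k^G(\cS_\eta)+\kappa_k(\Tr\phi(M'))-\kappa_k^G(\Tr\phi)+O_\prec(n^{-1/2}t^{-3p}).
\]
The error is $O_\prec(n^{-1/5})$.

Let $m_{sc}$ be the Stieltjes transform of $\rho_{sc}$. We have $m_{sc}(z_l)=e^{-t/2}m_{sc}(\gamma_l+i0)$ and $zm_{sc}(z)=-1-m_{sc}(z)^2$. These give
\[
\int\phi'(u)\rho_{sc}(u)\,du=e^{-t/2}\alpha_1,\qquad\int u\phi'(u)\rho_{sc}(u)\,du=e^{-t}\alpha_2 .
\]
The fourth moment of the entries of $M'(t)$ differs from that for $M_n$ by $O(t)$. By Lemma \ref{CES}, the $k$-th cumulant of $\cS_\eta$ under $M(t)$ is thus
\[
\kappa_k^G(\cS_\eta)+\mathbf 1_{\{k=2\}}\Delta+O(n^{-c}).
\]
Cumulants are polynomials in moments, and $t_0=t_0^{1/5}\eta^4$. So Lemma \ref{extra} extends this formula to $t=0$.

In particular $\|\cS_\eta^\circ\|_p$ is bounded for $M_n$. Lemma \ref{remove} now lets us replace $\cS_\eta$ by $\cS$ on both sides. If $a=0$, we may take $\phi=0$, and the same argument applies to the mean. This proves (i). Part (ii) follows from (i) and Section 3.
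\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Normalize $\|a\|=1$. By Theorem \ref{t2}, only the lower bound on the variance remains to be shown. Since $\sigma^2>0$ and $\E|w_{12}|^4\ge1$, we have $\Delta\ge-\beta^{-1}(2\alpha_1^2+\alpha_2^2)$. So it suffices to prove, for the Gaussian ensembles, that
\begin{equation}\label{lower}
\Var\cL[a]-\beta^{-1}(2\alpha_1^2+\alpha_2^2)\ge c .
\end{equation}
Let $\varepsilon_0$ be a small constant.

Suppose first that $|a|\le\varepsilon_0$. Proposition \ref{slow} gives
\[
\Var\cL[a]=\beta^{-1}\ip a{A^{-1}a}+O(\varepsilon_0)+o(1).
\]
Write $a=a'+a''$, where $a'$ is the orthogonal projection of $a$ on the eigenvectors $\mathbf 1$ and $\zeta$ of $A$. By Lemma \ref{hermite},
\[
a'_j=\frac{\alpha_1+\alpha_2\gamma_j+o(1)}n,\qquad\ip{a'}{A^{-1}a'}=2\alpha_1^2+\alpha_2^2+o(1).
\]
Let $u$ be a tent function of height one on either of the two intervals outside $I$. Then $\ip u{Au}\le C$ and $\ip{a'}u=-\ip{a''}u$. The two choices of $u$ give
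\[
|\alpha_1|+|\alpha_2|\le C\ip{a''}{A^{-1}a''}^{1/2}+o(1).
\]
Since $\ip a{A^{-1}a}\ge c$, it follows that $\ip{a''}{A^{-1}a''}\ge c$. This is \eqref{lower} when $\varepsilon_0$ is small.

Suppose now that $|a|>\varepsilon_0$, and put
\[
Q=\frac{\alpha_1}n\sum_jx_j+\frac{\alpha_2}{2n^2}\sum_jx_j^2 .
\]
Gaussian integration by parts gives
\[
\Cov\Big(\Phi,\sum x_j\Big)=\frac{2n}\beta\E\sum\partial_j\Phi,\qquad \Cov\Big(\Phi,\frac12\sum x_j^2\Big)=\frac n\beta\E\sum x_j\partial_j\Phi .
\]
Hence the left side of \eqref{lower} is $\Var\Phi+o(1)$ for $\Phi=\cL[a]-Q$. Lemma \ref{HS}, extended by approximation to this $\Phi$, shows that for admissible $\chi$ and $m=1/(2n)$
\[
(\E\ip{\nabla\Phi}\chi)^2\le\beta\Var\Phi\;\E\q(\chi,\chi).
\]
Take $\chi_j=a_j\vartheta(2g_{j-1}/u_0-1)\vartheta(2g_j/u_0-1)$, with $u_0$ from Lemma \ref{gauss}(iii). This field is admissible, because $\chi_j$ vanishes near the collisions of $x_j$. By \eqref{far} and Lemma \ref{moments}, $\E\q(\chi,\chi)\le C|a|^2$. Moreover $\E\ip a\chi\ge|a|^2/2$ and $\E\ip{\nabla Q}\chi=O(n^{-1/2})$. Thus $\Var\Phi\ge c\varepsilon_0^2$.
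\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Let $a_l=f'(\gamma_l)\mathbf 1_{\{l\in J_n\}}\ge0$. The function $1/(\omega+1/n)$ is convex and decreasing on $[0,\pi]$, so its cosine coefficients are nonnegative. Hence $\|a\|^2\ge2|a|^2\log n$, and Theorem \ref{t1} applies. By rigidity, $n\sum_{J_n}f(\lambda_l)-\cL[a]$ is a constant plus $O_\prec(\#J_n/n)$. The latter is $o(\|a\|)$ in $L^2$.
\end{proof}

\section{Appendix}

We list the known results used above. Those for Wigner matrices are uniform in the constants of Condition $\mathbf C$. Some sources normalize the row sums of the variances to be exactly one. This amounts to a scalar factor $1+O(1/n)$ and a change of $t$ by a similar factor, which affects none of our estimates.

\begin{lem}[\cite{EYY}; {\cite[Lemma 10.2]{BK}}]\label{rigid}
Under Condition $\mathbf C$, $|x_j-n\gamma_j|\prec s_j$ for all $j$. For $\varepsilon,D>0$, with probability $1-O(n^{-D})$,
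\[
\sup_{E\in\R}\max_{j,k}|(M_n-E-in^{\varepsilon-1})^{-1}_{jk}|\le C .
\]
For any Hermitian $M$, the function $y\max\{1,\max_{j,k}|(M-E-iy)^{-1}_{jk}|\}$ is nondecreasing in $y>0$.
\end{lem}

\begin{lem}[{\cite[Chapters 6 and 8]{Sz}}; \cite{ABCOP}]\label{hermite}
Let $h_1<\dots<h_n$ be the zeros of the Hermite polynomial for the weight $e^{-u^2}$, and let $\zeta=\sqrt{2n}\,h$. Then $\zeta_{j+1}-\zeta_j\asymp s_j$ and $|\zeta_j-n\gamma_j|\le Cs_j$.

Let $B$ be the matrix of the form $\sum_{j<k}(v_j-v_k)^2/(h_j-h_k)^2$, so that $A=(1+B)/(2n)$. Its eigenvalues are $0,1,\dots,n-1$, and the first two eigenvectors are $\mathbf 1$ and $h$. Moreover,
\[
6\sum_{j<k}\frac{(v_j-v_k)^2}{(h_j-h_k)^4}=\ip v{B(B+2)v}.
\]
\end{lem}

\begin{lem}\label{gauss}
For GOE and GUE the following hold, uniformly for $l\in[\delta n,(1-\delta)n]$.

(i) $|\E x_l-n\gamma_l|\le C$ \cite[Theorems 1.4 and 1.5]{LS1}.

(ii) $\Prob(g_l\le u)\le C_\varepsilon n^\varepsilon u^2$ for $u\ge n^{-1}$ \cite[Corollary B.2]{BEYY}.

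(iii) The law of $\rho_{sc}(\gamma_l)g_l$ converges to the Gaudin--Mehta law \cite{EY}. In particular $\Prob(g_l\le u_0)\le1/4$ for some constant $u_0>0$ and all large $n$.
\end{lem}

The next lemma is the macroscopic tracial case of \cite[Theorem 2.4]{CES}, applied to $\phi/\|\phi\|_{C^2}$. We have integrated by parts in its variance formula.

\begin{lem}\label{CES}
Assume Condition $\mathbf C$, and let $\phi\in C^2_c((-3,3))$. For $k\ge2$,
\[
\kappa_k(\Tr\phi(M_n))=\mathbf 1_{\{k=2\}}V(\phi)+O(n^{-1/2+\varepsilon}\|\phi\|_{C^2}^k).
\]
Here $V(\phi)=O(\|\phi\|_{C^2}^2)$, and $V(\phi)-V^G(\phi)$ is the expression $\Delta$ with $\alpha_1,\alpha_2$ replaced by $\int\phi'\rho_{sc}$ and $\int u\phi'\rho_{sc}$.
\end{lem}

The last lemma is \cite[Theorem 3.1 and Corollary 3.2]{B}; see also \cite[Section 2.2]{LS2}. The coupling runs two Dyson Brownian motions with the same noise, started from $M'$ and $G'$.

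\begin{lem}\label{homog}
Let $M'$ satisfy Condition $\mathbf C$, and let $n^{-0.9}\le t\le n^{-c}$. There is a coupling of $M'$, a Gaussian matrix $G'$ and two vectors $x,y$ with the following properties. The vector $x/n$ is distributed as the spectrum of $e^{-t/2}M'+\sqrt{1-e^{-t}}\,G$, and $y/n$ as a Gaussian spectrum. The pair $(G',y)$ is independent of $M'$, and its law does not depend on that of $M'$. For $l\in I_3$,
\begin{align*}
x_l-y_l&=\sum_jp_l(\gamma_j)\big(\lambda_j(M')-\lambda_j(G')\big)+O_\prec\Big(\frac1{nt}\Big),\\
x_{l+1}-x_l&=y_{l+1}-y_l+O_\prec\Big(\frac1{nt}\Big),
\end{align*}
where
\[
p_l(u)=e^{-t/2}\,\frac{\im(u-z_l)^{-1}}{\im m_{sc}(z_l)},\qquad z_l=\gamma_l\cosh\frac t2+i\sqrt{4-\gamma_l^2}\,\sinh\frac t2 .
\]
\end{lem}

The factor $e^{-t/2}$ appears because \cite{B} works with differences multiplied by $e^{t/2}$. We use only that it is $1+O(t)$.

\end{document}
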